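\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}

\title{The possible values of asymptotic Castelnuovo--Mumford regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Suppose that $\cI$ is an ideal sheaf on complex projective space $\PP^n$, different from $0$ and $\cO_{\PP^n}$. Its regularity is
\[
\reg(\cI)=\min\{t\in\ZZ\mid H^i(\PP^n,\cI(t-i))=0\text{ for all }i>0\}.
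\]
This is also the regularity of the saturated homogeneous ideal of $\cI$. The regularity of the powers of a homogeneous ideal is eventually a linear function with integral slope ([CHT], [K]). For the sheaves $\cI^m$ the slope
\begin{equation}\label{limit}
\lim_{m\to\infty}\frac{\reg(\cI^m)}{m}
\end{equation}
can be irrational. Cutkosky ([C], Theorem 10) found nonsingular curves in $\PP^3$ for which it is a quadratic irrationality $a+\sqrt{b^2+c^2}$, for instance $9+\sqrt2$.

Cutkosky, Ein and Lazarsfeld [CEL] proved that the limit \eqref{limit} always exists, and identified it with a nef threshold $s(\cI)$ on the blow up of $\cI$. It is therefore an algebraic number, by a theorem of Campana and Peternell [CP]. Niu [N] showed that $\reg(\cI^m)-m\,s(\cI)$ is bounded. Further irrational thresholds come from abelian varieties ([CEL], [B]). These can have any degree (cf.\ [A]), but they are eigenvalues of Hermitian matrices and so are totally real. By OpenAI's recent proof of Nagata's conjecture and its higher dimensional analogue ([O1], [O2], [O3]), the ideal of $r$ very general points of $\PP^n$ has $s=r^{1/n}$ for large $r$. It suffices that $r\ge3^n$ ([I]).

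In this paper we determine all values of \eqref{limit}. Call a real algebraic number \emph{maximal} if it is the largest real root of its minimal polynomial over $\QQ$. Nothing is required of the nonreal roots. We prove the following in Theorem \ref{main}.

\begin{quote}\itshape
A real number $\lambda$ is the limit \eqref{limit} for an ideal sheaf on some projective space if and only if $\lambda=1$, or $\lambda\ge2$ is a maximal algebraic number. Each such $\lambda$ is attained by the ideal sheaf of a nonsingular irreducible variety.
\end{quote}

For example, $4-\sqrt[3]{2}$ occurs, as does every Pisot or Salem number greater than $2$. The conjugate $9-\sqrt2$ of Cutkosky's number does not occur.

The dimension of the projective space in this result depends on $\lambda$. For a fixed projective space we find, in Theorem \ref{fields}, which irrationalities appear.

\begin{quote}\itshape
The fields generated by the limits \eqref{limit} of ideal sheaves on $\PP^n$ are exactly the number fields $K\subset\RR$ with $[K:\QQ]\le n$.
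\end{quote}

In particular every real cubic field already appears on $\PP^3$.

The restrictions are easy, and are proved in Section 2. To realize $\lambda$, we multiply its minimal polynomial by a rational polynomial so that the product $p(t)$ satisfies the inequalities of Hodge type strictly at $\lambda$. A small perturbation of $p$ is then an intersection polynomial $(tH-B)^n$ with $\lambda H-B$ ample. Blowing up points removes the perturbation, and we show that the resulting class, which has self-intersection zero, is still nef.

This last step is a statement of Nagata type for the irrational class $\lambda H-B$. It does not follow by approximation from the theorems on line bundles in [O3], [I] and [LU], since the number of points which they require grows with the denominator of the approximating class. We prove what is needed in Sections 3 and 4, without quoting those theorems. The methods of Section 3 are OpenAI's, adapted to polytopes with real vertices. Section 4 is modelled on the singular polarizations of Opshtein [Op] and the pseudo-balls of Buse, Hind and Opshtein [BHO] in symplectic four-manifolds.

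\section{Preliminaries on the $s$-invariant}

Varieties are integral and defined over $\CC$. Divisors are Cartier, with real coefficients allowed, and a divisor and its pullbacks are denoted by the same letter.

Let $H$ be an ample divisor on a nonsingular projective variety, and let $\cI$ be a nonzero proper ideal sheaf. On the blow up of $\cI$ write $\cI\cdot\cO=\cO(-E)$, and set
\[
s_H(\cI)=\min\{t\in\RR\mid tH-E\text{ is nef}\}.
\]
The divisor $tH-E$ is ample for $t\gg0$, so it is ample exactly when $t>s_H(\cI)$. On projective space $H$ is a hyperplane, and we write $s(\cI)$. If $\cI(d)$ is globally generated, then $s(\cI)\le d$.

\begin{theorem}[{[CEL], Theorem 3.2 and Section 1}]\label{cel}\leavevmode
\begin{enumerate}
\item On projective space, $\lim\reg(\cI^m)/m=s(\cI)$.
\item If $Z\subset P\subset\PP^N$ are nonsingular varieties and $s(\cI_P)<s_H(\cI_{Z/P})$, then $s(\cI_Z)=s_H(\cI_{Z/P})$.
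\end{enumerate}
\end{theorem}

\begin{theorem}[{[CP]; [L], Theorem 2.3.18}]\label{cp}
An $\RR$-divisor $L$ on a projective variety is ample if and only if $(L^{\dim V}\cdot V)>0$ for every subvariety $V$ of positive dimension.
\end{theorem}

\begin{lemma}\label{necessary}
Let $\cI$ be a nonzero proper ideal sheaf on $\PP^n$, and let $s=s(\cI)$. Then $s$ is a maximal algebraic number of degree at most $n$, and either $s=1$ or $s\ge2$.
\end{lemma}

\begin{proof}
The divisor $sH-E$ is nef and not ample. By Theorem \ref{cp} there is a subvariety $V$ of the blow up such that $((tH-E)^{\dim V}\cdot V)\in\ZZ[t]$ vanishes at $s$. This polynomial has degree at most $n$ and is positive for $t>s$. The first assertion follows.

Suppose that $s<2$, and let $Z$ be the zero set of $\cI$. If $\ell$ is a line not contained in $Z$, then intersecting $sH-E$ with its strict transform shows that $\cO_\ell/\cI\cO_\ell$ has length at most $1$. Hence $Z$ contains all of its secant lines, and is a linear space. Moreover, at any point of $Z$, the differentials of the local sections of $\cI$ cannot all vanish on a vector not tangent to $Z$. Thus $\cI=\cI_Z$ by Nakayama's lemma, and $s=1$.
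\end{proof}

\section{Preliminaries on interpolation}

By a \emph{simplex} we always mean a set
\[
\Delta(a_1,\dots,a_n)=\Big\{u\in\RR_{\ge0}^n\Bigm|\sum u_i/a_i\le1\Big\},
\]
where the \emph{sides} $a_i$ are positive real numbers. For a convex polytope $P\subset\RR^n$ put $|P|=n!\operatorname{vol}(P)$. Let $P*h\subset\RR^{n+1}$ be the pyramid with base $P\times\{0\}$ and apex $(0,h)$. Thus $|P*h|=h|P|$ and $\Delta(a)*h=\Delta(a,h)$. For a simplex $\Delta$ and a real number $k\ge0$ set
\[
J_k(\Delta)=\CC\{z_1,\dots,z_n\}/(z^u\mid u\notin k\Delta).
\]

Let $W$ be a finite dimensional space of sections of a line bundle on a connected complex $n$-manifold $U$. A \emph{chart} is a system of holomorphic coordinates centred at a point of $U$. A list $\cS=(\Delta_1,\dots,\Delta_r)$ of simplices, together with a chart and a local trivialization for each of them, gives a map
\[
W\longrightarrow\bigoplus_jJ_k(\Delta_j).
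\]
Its kernel does not depend on the trivializations. Let $\delta_k(W,\cS)$ be the least dimension of the kernel over all choices of charts. Semicontinuity of the rank has two consequences.
\begin{enumerate}
\item[(a)] The minimum is attained by charts with general jets of high order. In particular $\delta_k$ does not change if $U$ is shrunk.
\item[(b)] If a basis of $W_t$ converges locally uniformly to a basis of $W$ as $t\to0$, then $\delta_k(W_t,\cS)\le\delta_k(W,\cS)$ for small $t$.
\end{enumerate}
Also, passing to a subspace of codimension $c$ lowers $\delta_k$ by at most $c$, and does not raise it.

Put $|\cS|=\sum|\Delta_j|$. We say that a family $W_\bullet=(W_k)$ of such spaces, indexed by the real numbers $k\ge0$, is \emph{packed by} $\cS$, and write $W_\bullet\succ\cS$, if
\[
\dim W_k=|\cS|\,\frac{k^n}{n!}+o(k^n)\qquad\text{and}\qquad\delta_k(W_k,\cS)=o(k^n).
\]
For a bounded set $\Lambda\subset\RR^n$ let $M(\Lambda)$ be the space of functions on $(\CC^*)^n$ spanned by the $z^u$ with $u\in\Lambda\cap\ZZ^n$. For a polytope $P$ we write $P\succ\cS$ if the family $M(kP)$ is packed by $\cS$.

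By (a) we have $\Delta\succ\Delta$ for every simplex. The relation $P\succ\cS$ is unaffected by permuting the sides of a member of $\cS$, and by the action of $GL_n(\ZZ)$ on $P$. It is also unaffected by real translations of $P$: up to multiplication by a monomial, they change only $O(k^{n-1})$ of the monomials in $M(kP)$.

\begin{lemma}\label{initial}
Fix $r$ charts on $U$ with trivializations, and affine functions $w_1,\dots,w_r$ on $\RR^n$ with positive linear coefficients. Give the weight $w_j(u)$ to the monomial $z^u$ in the $j$th chart. Call a term of a nonzero $f\in W$ initial if it has least weight among the terms of all $r$ expansions of $f$. Suppose that $\Lambda_j\subset\NN^n$ is a finite set containing the exponents of all initial terms in the $j$th chart, for all such $f$. If $\cS$ is the union of lists $\cS_1,\dots,\cS_r$, then
\[
\delta_k(W,\cS)\le\sum_j\delta_k(M(\Lambda_j),\cS_j).
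\]
\end{lemma}

\begin{proof}
Choose a basis $f_1,\dots,f_d$ of $W$ compatible with the filtration by least weight. The sums $\operatorname{in}(f_i)$ of their initial terms are linearly independent in $\bigoplus_jM(\Lambda_j)$. For $t>0$, rescale the coordinates and the trivialization in each chart so that a term of weight $w$ is multiplied by $t^w$. After division by the appropriate power of $t$, the section $f_i$ converges to $\operatorname{in}(f_i)$ as $t\to0$, locally uniformly on the disjoint union of $r$ copies of $\CC^n$. On the $j$th copy take charts which compute $\delta_k(M(\Lambda_j),\cS_j)$, and apply semicontinuity.
\end{proof}

\begin{lemma}\label{formal}\leavevmode
\begin{enumerate}
\item If $W_\bullet\succ(\Delta_1,\dots,\Delta_r)$ and $\Delta_j\succ\cS_j$ for all $j$, then $W_\bullet$ is packed by the union of the $\cS_j$.
\item If $P\succ(\Delta_1,\dots,\Delta_r)$, then $P*h\succ(\Delta_1*h,\dots,\Delta_r*h)$.
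\item Let $P$ be a polygon lying over the interval $[0,w]$. Suppose that the region under the graph of the length of its vertical chords is a triangle of height $c$. Then $P\succ\Delta(w,c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case the volumes agree, so we need only estimate $\delta_k$.

(1) Take charts computing $\delta_k(W_k,(\Delta_1,\dots,\Delta_r))$, and let $W$ be a complement of the kernel. Let $w_j$ be the linear function with $\Delta_j=\{u\ge0\mid w_j(u)\le1\}$. Every nonzero element of $W$ has a term of weight at most $k$. Hence Lemma \ref{initial} applies with $\Lambda_j=k\Delta_j\cap\NN^n$.

(2) If $y$ is the new variable, then
\[
M(k(P*h))=\bigoplus_{0\le i\le kh}M((k-i/h)P)\,y^i,\qquad
J_k(\Delta_j*h)=\bigoplus_{0\le i\le kh}J_{k-i/h}(\Delta_j)\,y^i .
\]
By (a) we may work on $(\CC^*)^n\times\CC$. Use products of general charts on $(\CC^*)^n$ with the coordinate $y$ at $y=0$. The kernel is a direct sum of $O(k)$ spaces whose dimensions are uniformly $o(k^n)$.

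(3) Let $0\ne f=\sum_mx^mf_m(y)\in M(kP)$ vanish to order exactly $j$ along $y=1$. If $f_m\neq0$, the chord of $kP$ over $m$ has length at least $j$. These $m$ lie in an interval of length $w(k-j/c)$. The coefficient of $(y-1)^j$ in $f$ therefore vanishes at $x=1$ to an order $i\le w(k-j/c)$. So $f$ is nonzero in $J_k(\Delta(w,c))$, in the chart $(x-1,y-1)$.
\end{proof}

The next lemma uses the degeneration to a cubic and the theta functions of [O1] (cf.\ [T]). Its second part, and Lemma \ref{thin}, are forms of the simplex exchange of [O3] (cf.\ [I], [LU]).

\begin{lemma}\label{cubic}
Let $T=\conv\{(0,0),(a,0),(a',h),(0,h)\}$, where $a'\ge0$ and $a-a'\ge h>0$.
\begin{enumerate}
\item $T\succ\Delta(3(a+a'),h/3)$.
\item If $a'=0$, then $T\succ\Delta(ah/e,e)$ whenever $0<e\le h/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\sigma=(a-a')/h\ge1$ and $d(v)=3a-9\sigma v$. For $\phi\in\RR$ the polygon
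\[
T_\phi=\{(u,v)\mid 0\le v\le h/3,\ \phi v\le u\le\phi v+d(v)\}
\]
has the same area as $T$. We claim that $T_\phi\succ\cS$ implies $T\succ\cS$.

The lemma follows from this claim and Lemma \ref{formal}(3). For (1) take $\phi=9a/h$. The vertices of $T_\phi$ are then $(0,0)$, $(3a,0)$, $(3a+3a',h/3)$ and $(3a,h/3)$, so one diagonal is vertical. For (2) put $w=ah/e\ge3a$ and take $\phi=3w/h$. The vertices are then $(0,0)$, $(3a,0)$ and $(w,h/3)$.

To prove the claim we may change $\phi$ by an integer, and so assume that $\phi=9\sigma\theta$ with $0<\theta<1$. Then $T_\phi$ is a translate of
\[
T'=\{(u,v)\mid0\le v\le h/3,\ -\theta d(v)\le u\le(1-\theta)d(v)\}.
\]
Fix $k$. For the integers $j\ge0$ with $3j+2\le kh$ put $d_j=3\lfloor ka-\sigma(3j+2)\rfloor\ge0$. We have $0\le kd(j/k)-d_j=O(1)$.

Let $\Gamma$ be a nonsingular cubic $g=y^3+\alpha y+\beta-x^2=0$, with point $o$ at infinity. The monomials $x^iy^l$ with $i\ge0$, $0\le l\le2$ and $3i+2l\le d_j$ form a basis of $H^0(\Gamma,\cO(d_jo))$. The corresponding polynomials $g^jx^iy^l$ have degree at most $kh$ in $y$. They have degree at most $ka$ when $x,y$ are given the degrees $1,\sigma$. Thus they lie in $M(kT)$. They are linearly independent, and by counting they span a subspace of codimension $O(k)$.

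Near a finite point of $\Gamma$ take $g$ as one of the coordinates. Substitute $g=t\zeta$, divide $g^jx^iy^l$ by $t^j$, and let $t\to0$. By (a) and (b),
\begin{equation}\label{cone}
\delta_k(M(kT),\cS)\le\delta_k(W_\Gamma,\cS)+O(k),\qquad W_\Gamma=\bigoplus_jH^0(\Gamma,\cO(d_jo))\,\zeta^j .
\end{equation}
Here $W_\Gamma$ is a space of functions on $(\Gamma\setminus\{o\})\times\CC$, and the error term is independent of $\Gamma$.

Now take $\Gamma=\CC^*/q^{\ZZ}$ with $0<q<1$, and let $o$ be the class of $1$. For $d\ge1$ the series
\[
\vartheta_{d,m}(z)=\sum_{l\in\ZZ}(-1)^{dl}q^{ml+dl(l-1)/2}z^{m+dl}
\]
satisfies $\vartheta_{d,m}(qz)=(-z)^{-d}\vartheta_{d,m}(z)$. The zeros of $\vartheta_{1,0}$ are simple and form the set $q^\ZZ$. Hence $\vartheta_{d,m}/\vartheta_{1,0}^d\in H^0(\Gamma,\cO(do))$. Substituting $z=q^\theta\xi$ gives
\[
q^{-\theta m}\vartheta_{d,m}(q^\theta\xi)=\sum_l(-1)^{dl}q^{(m+\theta d)l+dl(l-1)/2}\xi^{m+dl}.
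\]
If $0<m+\theta d<d$, the exponent of $q$ is positive for all $l\ne0$. The sum then tends to $\xi^m$ as $q\to0$, locally uniformly on $\CC^*$. In particular $\vartheta_{1,0}(q^\theta\xi)\to1$.

Thus a subspace of $W_\Gamma$ of codimension $O(k)$ converges to the span of the $\xi^m\zeta^j$ with $-\theta d_j<m<(1-\theta)d_j$. This span lies in $M(kT')$. Taking $q$ small in \eqref{cone}, we obtain $\delta_k(M(kT),\cS)\le\delta_k(M(kT'),\cS)+O(k)$, which proves the claim.
\end{proof}

\begin{lemma}\label{thin}
Let $\Delta$ be an $n$-dimensional simplex whose sides are at least $3e>0$. Let $b_1,\dots,b_r$ be positive numbers with $(b_1+\dots+b_r)e^{n-1}=|\Delta|$. Then $\Delta$ is packed by the simplices $\Delta(b_j,e,\dots,e)$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta(a_1,\dots,a_n)$ with $a_1$ the longest side. Lemmas \ref{cubic}(2) and \ref{formal}(2) give $\Delta\succ\Delta(a_1a_2/e,e,a_3,\dots,a_n)$, and the first side is still the longest. Treating $a_3,\dots,a_n$ in the same way and using Lemma \ref{formal}(1), we get $\Delta\succ\Delta(b,e,\dots,e)$ with $b=\sum b_j$. In dimension one $\Delta(b)\succ(\Delta(b_1),\dots,\Delta(b_r))$, since a nonzero polynomial has no more roots than its degree. Apply Lemma \ref{formal}(1) and (2) again.
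\end{proof}

We finish this section by passing from packings to nef divisors, with a standard differentiation argument.

\begin{lemma}\label{nef}
Let $L$ be an ample $\RR$-divisor on a projective variety $X$ of dimension $n\ge2$. Let $L_k$ be line bundles such that the numerical classes $L_k-kL$ are bounded. Suppose that the family $H^0(X,L_k)$, on the nonsingular locus of $X$, is packed by $r$ copies of $\Delta(e,\dots,e)$. Then $L-e\sum E_i$ is nef on the blow up of $r$ very general points $p_i$, with exceptional divisors $E_i$.
\end{lemma}

\begin{proof}
For these simplices the kernel depends only on the centres of the charts. At very general points it has minimal dimension for every integer $k$. Comparing dimensions, we see that the cokernel of
\begin{equation}\label{jets}
H^0(X,L_k)\longrightarrow\bigoplus_i\cO_X/\mathfrak m_{p_i}^{\lfloor ke\rfloor+1}
\end{equation}
has dimension $o(k^n)$.

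If the divisor is not nef, there are a curve $C\subset X$ and a number $0<e'<e$ with $(L\cdot C)<e'\sum\operatorname{mult}_{p_i}C$. We may assume that $p_1\in C$. Let $Y$ be a resolution of the blow up which is an isomorphism over its nonsingular locus. Let $C'\subset Y$ be the strict transform of $C$, with normalization $\nu:\widetilde C\to Y$, and fix $x\in C'\cap E_1$. The divisor $D_k=L_k-\lceil ke'\rceil\sum E_i$ has $(D_k\cdot C')\le-\eta k$ for some $\eta>0$ and all large $k$. Embed $\nu^*\Omega_Y$ in a direct sum of line bundles of some degree $b>\eta/e'$, and put $c=\eta/b<e'$.

Suppose that $0\ne f\in H^0(X,L_k)$ vanishes to order at least $ke'$ at every $p_i$, and has multiplicity $m$ at a general point of $C$. Regard $f$ as a section of $D_k$. Its Taylor term of order $m$ along $C'$ is a nonzero section of $\nu^*(S^m\Omega_Y\otimes\cO(D_k))$. Hence $mb-\eta k\ge0$, that is, $m\ge ck$. The strict transform of the divisor of $f$ therefore has multiplicity at least $ck$ at $x$. So the leading form of $f$ at $p_1$ vanishes to order at least $ck$ at $x\in E_1=\PP^{n-1}$.

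In each degree between $ke'$ and $ke$ this imposes at least $(ck)^{n-1}/(n-1)!$ conditions on the leading form. The cokernel of \eqref{jets} then has dimension at least a positive multiple of $k^n$, a contradiction.
\end{proof}

\section{Construction of nef divisors}

Let $X$ be a projective variety of dimension $n\ge2$, possibly singular. Fix very ample divisors $A_1,A_2$, and positive numbers $a_1,a_2$ with $a_1/a_2\notin\QQ$. Set
\[
L=a_1A_1+a_2A_2,\qquad L_k=\lfloor ka_1\rfloor A_1+\lfloor ka_2\rfloor A_2 .
\]
For a subvariety $V$ of dimension $d\ge1$, let $(V,L)$ denote the family $H^0(V,L_k|_V)$ on the nonsingular locus of $V$. By Riemann--Roch and Fujita's vanishing theorem, these spaces have dimension $(L^d\cdot V)k^d/d!+O(k^{d-1})$.

The next lemma packs $X$ by pyramids over two divisors, and joins some of the pyramids in pairs at points where the divisors cross. The estimate at a crossing is analogous to the one at a node in [O2].

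\begin{lemma}\label{glue}
For $i=1,2$ let $D_i\in|A_i|$ be integral, with $(D_i,L)\succ\cS_i$. Let $m\ge0$, and suppose that $A_1$ and $A_2$ separate $1$-jets at any $m$ distinct nonsingular points. Suppose that for $1\le j\le m$ the $j$th members of $\cS_1$ and $\cS_2$ are respectively
\[
\Delta(b_j,e_j,\dots,e_j)\quad\text{and}\quad\Delta(a_1,e_j,\dots,e_j),
\qquad\text{with }e_j\le a_1,\ \ b_j\ge a_1+a_2 .
\]
Then $(X,L)$ is packed by the $m$ simplices $\Delta(3(b_j+a_2),a_1/3,e_j,\dots,e_j)$, together with the simplices $\Delta*a_i$, where $\Delta$ runs over the remaining members of $\cS_i$ and $i=1,2$.
\end{lemma}

\begin{proof}
The proposed list $\cS$ has $|\cS|=a_1|\cS_1|+a_2|\cS_2|=L^n$. It remains to bound the kernel. Fix $k$. The implied constants below do not depend on $k$.

Let $0=k_0<k_1<\dots<k_N$ be the numbers $t\in[0,k]$ for which $ta_1$ or $ta_2$ is an integer. For $\nu\ge1$ there is just one $i=i(\nu)$ with $k_\nu a_i\in\ZZ$, and $L_{k_\nu}=L_{k_{\nu-1}}+A_i$. Also $L_{k_N}=L_k$. If $\sigma_i$ is a section of $A_i$ with integral divisor $D_i'$, then
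\[
G_\nu=H^0(X,L_{k_\nu})/\sigma_iH^0(X,L_{k_{\nu-1}})\subset H^0(D_i',L_{k_\nu}|_{D_i'}),\qquad i=i(\nu),
\]
has dimension independent of $\sigma_i$. Given a chart on $D_i'$ for each member of $\cS_i$, let $K_\nu$ be the kernel of $G_\nu\to\bigoplus_{\Delta\in\cS_i}J_{k_\nu}(\Delta)$. If $D_i'=D_i$ and the charts are general, the hypothesis gives
\begin{equation}\label{kernels}
\sum_\nu\dim K_\nu=o(k^n).
\end{equation}

\emph{Step 1.} We show that, keeping \eqref{kernels}, we can arrange the following.
\begin{enumerate}
\item[(i)] For $j\le m$ the $j$th charts on $D_1'$ and $D_2'$ have the same centre $p_j$. The two divisors are transversal at $p_j$, and the first coordinate axis of each chart is transversal to the other divisor.
\item[(ii)] Every other centre lies on only one of the two divisors.
\end{enumerate}
Let $Z_i$ parametrize the choices of $\sigma_i$ and of jets of the charts on $D_i'$, of high order and with distinct centres. It is smooth with irreducible fibres over an open subset of $H^0(X,A_i)$, so it is irreducible. The rank of $H^0(X,L_{k_\nu})\to\bigoplus J_{k_\nu}(\Delta)$ is lower semicontinuous. Hence on a dense open set $Z_i^\circ\subset Z_i$, the spaces $K_\nu$ with $i(\nu)=i$ have dimension no larger than for the choice made above.

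The tuples $(\sigma_i,p_1,\dots,p_m)$ with all $\sigma_i(p_j)=0$ form a vector bundle over the variety of $m$ distinct nonsingular points of $X$, and $Z_i$ maps onto an open subset of this bundle. So a general tuple $(p_1,\dots,p_m)$ is the tuple of first $m$ centres both for a point of $Z_1^\circ$ and for a point of $Z_2^\circ$. The fibre of $Z_i$ over this tuple is irreducible, for the same reason as $Z_i$. Conditions (i) and (ii) are open on the product of the two fibres, and they can be satisfied since the $A_i$ separate $1$-jets. A general point of this product has all the required properties.

\emph{Step 2.} To each centre $p$ we attach a chart on $X$, a simplex $\Sigma_p$ and a vector $v_p$. Note that $X$ is nonsingular at $p$, since a Cartier divisor through $p$ is.

Suppose that $p$ lies only on $D_i'$, and belongs to $\Delta\in\cS_i$. Extend the chart by a local equation of $D_i'$, and put
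\[
\Sigma_p=\Delta*(a_i/2),\qquad v_p=(0,\dots,0,a_i).
\]

Suppose that $p=p_j$. Take coordinates $(x,y,z)$, with $z=(z_1,\dots,z_{n-2})$, in which $D_1'=\{y=0\}$ and $D_2'=\{x=0\}$. The first axes of the two given charts are curves $\{y=0,\ z=\alpha(x)\}$ and $\{x=0,\ z=\beta(y)\}$. On replacing $z$ by $z-\alpha(x)-\beta(y)$, they become the $x$-axis and the $y$-axis. For $b\ge e$, the ideal defining $J_t(\Delta(b,e,\dots,e))$ is
\[
\sum_{l/b+l'/e>t}\mathfrak m^{l}I^{l'},
\]
where $\mathfrak m$ is the maximal ideal and $I$ is the ideal of the first axis. It thus depends only on that axis. So we may replace the two charts by $(x,z)$ and $(y,z)$ without changing any $K_\nu$. Put
\[
\Sigma_p=\Delta(b_j,a_1,e_j,\dots,e_j),\qquad v_p=(a_2,a_1,0,\dots,0).
\]

Let $P_p=\conv(\Sigma_p\cup\{v_p\})$. In the first case $P_p=\Delta*a_i$. In the second case $P_p=T*e_j*\dots*e_j$, where $T=\conv\{(0,0),(b_j,0),(a_2,a_1),(0,a_1)\}$. By Lemmas \ref{cubic}(1) and \ref{formal}(2), each $P_p$ is packed by the corresponding member of $\cS$.

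Write $\Sigma_p=\{u\ge0\mid\ell_p(u)\le1\}$ with $\ell_p$ linear. In both cases $\ell_p(v_p)>1$. We use the weights
\[
w_p(u)=\frac{\ell_p(u)-k}{\ell_p(v_p)-1}.
\]
Trivialize $A_i$ at each centre so that $\sigma_i$ becomes a coordinate function or $1$.

\emph{Step 3.} Choose $V_\nu\subset H^0(X,L_{k_\nu})$ mapping isomorphically onto a complement of $K_\nu$ in $G_\nu$. Put
\[
\tau_\nu=\prod_{i=1}^2\sigma_i^{\lfloor ka_i\rfloor-\lfloor k_\nu a_i\rfloor},\qquad
W=\bigoplus_{\nu\ge1}\tau_\nu V_\nu\subset H^0(X,L_k).
\]
By \eqref{kernels}, $W$ has codimension $o(k^n)$.

Let $0\ne f\in W$, and let $\nu$ be the largest index for which $f$ has a nonzero component. Then $f=\tau_\nu f'$, where the class of $f'$ in $G_\nu$ is not in $K_\nu$. Hence at some centre $p$ the section $f'$ has a term with exponent in $k_\nu\Sigma_p$.

At every centre $p$, the section $\tau_\nu$ is a monomial with exponent $(k-k_\nu)v_p+O(1)$. A term of $f'$ with exponent $u$ therefore gives a term of $f$ of weight
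\[
k-k_\nu+\frac{\ell_p(u)-k_\nu}{\ell_p(v_p)-1}+O(1).
\]
The least weight in $f$ is thus at most $k-k_\nu+O(1)$. Consequently every initial term of $f$, at any centre $p$, comes from an exponent $u$ with $\ell_p(u)\le k_\nu+O(1)$. The exponent of this initial term lies within a bounded distance of
\[
(k-k_\nu)v_p+k_\nu\Sigma_p\subset kP_p .
\]
Let $\Lambda_p$ be the set of points of $\NN^n$ within that distance of $kP_p$. Only $O(k^{n-1})$ of them lie outside $kP_p$. Lemma \ref{initial} now gives $\delta_k(W,\cS)=o(k^n)$.
\end{proof}

\begin{theorem}\label{packing}
Let $X$ be a projective variety of dimension $n\ge3$. Let $L$ be an ample $\RR$-divisor which is a real linear combination of two integral Cartier divisors. For all sufficiently large and divisible $r$, the divisor
\[
L-(L^n/r)^{1/n}(E_1+\dots+E_r)
\]
is nef on the blow up of $r$ very general points of $X$.
\end{theorem}

\begin{proof}
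Scale $L$ so that $L^n=1$. Numerically we can write $L=a_1A_1+a_2A_2$ as at the start of this section. Indeed, if $L$ spans a rational ray, take $A_1=A_2$ on that ray. Otherwise take rational ample classes on the two sides of $L$ in the given plane. Passing to multiples, we may assume that the $A_i$ are very ample and separate $1$-jets at any $2^{n-1}$ nonsingular points.

For every subvariety $V$ of dimension $d\ge1$, the family $(V,L)$ is packed by a list of $2^{d-1}$ simplices. For a curve we take $\Delta((L\cdot V))$, since $\deg L_k|_V\le k(L\cdot V)$. The general case follows by induction from Bertini's theorem and Lemma \ref{glue} with $m=0$.

We next obtain a packing of $(X,L)$ by simplices of rational volume. Choose integral $D_i\in|A_i|$, and lists $\cS_i$ of $2^{n-2}$ simplices with $(D_i,L)\succ\cS_i$. Put $m=2^{n-1}-1$, and number these simplices $\Delta_1,\dots,\Delta_{m+1}$, taking them alternately from $\cS_1$ and $\cS_2$. Call $a_i|\Delta|$ the \emph{mass} of a member $\Delta$ of $\cS_i$. The total mass is $L^n=1$.

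For $j=1,\dots,m$ in turn, modify the lists as follows. Choose $b_j>a_1+a_2$ and a sufficiently small $e_j>0$. One of $\Delta_j,\Delta_{j+1}$ is in $\cS_1$. By Lemmas \ref{thin} and \ref{formal}(1), it can be replaced by $\Delta(b_j,e_j,\dots,e_j)$ and one further simplex, which inherits its name. Split off $\Delta(a_1,e_j,\dots,e_j)$ from the other in the same way. The masses split off are
\[
a_1b_je_j^{n-2}\qquad\text{and}\qquad a_1a_2e_j^{n-2}.
\]
Since $n\ge3$, this pair can be varied freely in a nonempty open subset of $\RR^2$. We choose it so that its sum is rational, and so that the remaining mass of $\Delta_j$ is rational. This is possible because the two conditions define a translate of $\QQ^2$. Later steps do not affect $\Delta_j$. At the end the mass of $\Delta_{m+1}$ is also rational, as the total is $1$.

Lemma \ref{glue} now packs $(X,L)$ by simplices $\Delta$ with $|\Delta|\in\QQ$. Let $r$ be such that all $r|\Delta|$ are integers, and all sides of these simplices are at least $3e$, where $e=r^{-1/n}$. By Lemma \ref{thin}, each $\Delta$ is packed by $r|\Delta|$ copies of $\Delta(e,\dots,e)$. The theorem follows from Lemmas \ref{formal}(1) and \ref{nef}.
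\end{proof}

\begin{remark}\label{ample}
In Theorem \ref{packing}, put $e=(L^n/r)^{1/n}$. Then $L-\sum e_iE_i$ is ample whenever $0<e_i<e$ for all $i$.
\end{remark}

Indeed, intersecting with curves shows that $L-\sum e_i'E_i$ is nef if $0\le e_i'\le e$. The divisor in the remark is a proper convex combination of one of these and of $L-\epsilon\sum E_i$, which is ample for small $\epsilon>0$.

\section{Construction of an intersection polynomial}

Say that a monic polynomial $p\in\QQ[t]$ of degree $n\ge3$ is \emph{adapted} to $\lambda\in\RR$ if
\begin{equation}\label{adapted}
p(\lambda+u)=\sum_{i=1}^n\binom ni\alpha_iu^i,\qquad\alpha_1,\dots,\alpha_n>0,\qquad
\alpha_i^2>\alpha_{i-1}\alpha_{i+1}\quad(1<i<n).
\end{equation}
In particular $p(\lambda)=0$. The first part of the next lemma is a variation on P\'olya's theorem on positive polynomials.

\begin{lemma}\label{poly}\leavevmode
\begin{enumerate}
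\item Every maximal algebraic number has an adapted polynomial.
\item If $n\ge3$ and $K\subset\RR$ has degree at most $n$ over $\QQ$, then $K=\QQ(\lambda)$ for some $\lambda$ which has an adapted polynomial of degree $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f$ be the monic minimal polynomial of a maximal number $\lambda$. Write $f(\lambda+u)=uh(u)$, with $h=\sum_{j=0}^dh_ju^j$ and $h_d=1$. Since $\lambda$ is a simple root and the largest real root, $h>0$ on $[0,\infty)$. Therefore
\[
F(x)=\sum_jh_jx^j(1-x)^{d-j}
\]
is positive on $[0,1]$. Let $G(x)=\exp(-cx^2)$, with $c$ so large that $(\log(FG))''<0$ on $[0,1]$. For $N>d$ set
\[
g_N(u)=\sum_{l=0}^{N-d}\binom{N-d}{l}G(l/N)u^l .
\]
Write $(y)_j=y(y-1)\cdots(y-j+1)$. The coefficient of $u^i$ in $hg_N$ is $\binom NiF_N(i/N)$, where
\[
F_N(x)=\sum_jh_j\frac{(Nx)_j\,(N-Nx)_{d-j}}{(N)_d}\,G(x-j/N).
\]
As $N\to\infty$, $F_N$ tends to $FG$ in $C^2[0,1]$. Fix $N\ge2$ so large that $F_N$ is positive and strictly log-concave on $[0,1]$, and let $n=N+1$. Then
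\[
f(\lambda+u)g_N(u)=\sum_{i=1}^n\binom ni\,\frac in\,F_N\Big(\frac{i-1}{N}\Big)u^i .
\]
Hence $f(t)g(t)$ satisfies \eqref{adapted}, where $g(t)$ is the monic real polynomial proportional to $g_N(t-\lambda)$. The inequalities are strict, so they persist when $g$ is replaced by a nearby monic rational polynomial.

(2) Let $K=\QQ(\gamma)$, and choose $f\in\QQ[t]$ of degree $n$ having $\gamma$ as a simple root. For a rational number $\rho<\gamma$ close to $\gamma$, put $\lambda=1/(\gamma-\rho)$ and $p(t)=t^nf(\rho+1/t)/f(\rho)$. As $\rho\to\gamma$, the root $\lambda$ of $p$ tends to $+\infty$, while the other roots stay bounded. Thus
\[
\lambda^{-n}p(\lambda+\lambda u)\longrightarrow u(1+u)^{n-1}=\sum_{i=1}^n\binom ni\frac in\,u^i .
\]
The sequence $i/n$ is strictly log-concave. So $p$ is adapted to $\lambda$ when $\rho$ is close enough to $\gamma$.
\end{proof}

We now realize polynomials by graphs of monomial maps, following Huh's construction of varieties with prescribed log-concave multidegrees [H].

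\begin{lemma}\label{graph}
Let $p$ be adapted to $\lambda$, of degree $n$. Let $q\in\QQ[t]$ be monic of degree $n$ and sufficiently close to $p$, with $q(\lambda)>0$. Then there are an ideal sheaf $\cJ$ on $\PP^n$, with blow up $X$ and exceptional divisor $E$, a rational number $\rho$, and an integer $N_0>0$, such that $B=\rho H+E/N_0$ satisfies
\[
\lambda H-B\text{ is ample on }X,\qquad(tH-B)^n=q(t).
\]
\end{lemma}

\begin{proof}
Choose a rational number $\tau<\lambda$ close to $\lambda$, and write $q(\tau+u)=\sum_{i=0}^n\binom ni\beta_iu^i$. The number $\beta_0$ is small and positive, and $\beta_i$ is close to $\alpha_i$ for $i\ge1$. So $\beta_0,\dots,\beta_n$ is a positive, strictly log-concave sequence of rational numbers, with $\beta_n=1$. The ratios $c_j=\beta_{n-j}/\beta_{n-j+1}$ satisfy $c_1>\dots>c_n>0$. Choose $N_0$ so that all $d_j=N_0c_j$ are integers. Let $\cJ$ be generated by
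\[
x_0^{d_1}\qquad\text{and}\qquad x_0^{d_1-d_j}x_j^{d_j}\quad(1\le j\le n).
\]
Then $X\subset\PP^n\times\PP^n$ is the closure of the graph of the map given by these forms. Put $D=c_1H-E/N_0$. The two hyperplane classes restrict to $H$ and $N_0D$, so $D+uH$ is ample for $u>0$.

The number $(H^{n-j}\cdot(N_0D)^j)$ counts the common zeros of $j$ general linear combinations of $1,x_1^{d_1},\dots,x_n^{d_n}$ on a general $j$-dimensional affine subspace of $\CC^n$. After Gaussian elimination, these equations have the leading forms $x_1^{d_1},\dots,x_j^{d_j}$. They have no common zero at infinity on the subspace, so the count is $d_1\cdots d_j$ by B\'ezout's theorem. Hence
\[
(H^{n-j}\cdot D^j)=c_1\cdots c_j=\beta_{n-j},
\]
and $(D+uH)^n=q(\tau+u)$. Take $B=\tau H-D$, that is, $\rho=\tau-c_1$.
\end{proof}

The variety $X$ may be singular, and $H$ is not ample on it. Correcting these two defects changes the intersection polynomial slightly. We remove the change by blowing up additional points.

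\begin{lemma}\label{pair}
Let $\lambda>0$ be a maximal algebraic number. There are a nonsingular projective variety $Y$ and $\QQ$-divisors $A$, $B$ on $Y$ such that $A$ is ample, and $\lambda A-B$ is nef but not ample.
\end{lemma}

\begin{proof}
By Lemma \ref{poly}(1) there is a polynomial $p$ adapted to $\lambda$, of some degree $n\ge3$. Choose a rational number $C$ with $C\lambda^n>n(\lambda+n)^n$. For a small rational $\epsilon>0$, Lemma \ref{graph} applies to
\[
q(t)=\kappa\Big(p(t)+\epsilon Ct^n+\epsilon\sum_{j=1}^n(t+j)^n\Big),\qquad\kappa=\frac1{1+\epsilon(C+n)}.
\]
Let $Y_1$ be a projective resolution of the resulting variety $X$, and let $B_1$ be the pullback of the resulting divisor $B$. Put $A_1=H+\eta R$, where $R$ is an ample divisor on $Y_1$ and $\eta>0$ is small and rational. Then $A_1$ and $\lambda A_1-B_1$ are ample.

The polynomials $(t+j)^n$, for $0\le j\le n$, form a basis of the rational polynomials of degree at most $n$. So we can write
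\[
(tA_1-B_1)^n=\kappa p(t)+\sum_{j=0}^n\gamma_j(t+j)^n,\qquad\gamma_j\in\QQ .
\]
As $\eta\to0$, we have $\gamma_0\to\kappa\epsilon C$ and $\gamma_j\to\kappa\epsilon$ for $j\ge1$. Put $\gamma=\gamma_1+\dots+\gamma_n$. Fix $\eta$ so that all $\gamma_j>0$ and $\gamma_0\lambda^n>\gamma(\lambda+n)^n$. Then
\begin{equation}\label{room}
A_1^n>\gamma,\qquad(\lambda A_1-B_1)^n>\gamma(\lambda+n)^n .
\end{equation}

For $N$ large and divisible, let $Y_2$ be the blow up of $\gamma N^n$ very general points of $Y_1$. Divide the points into groups of $\gamma_jN^n$, for $1\le j\le n$, and let $F_j$ be the sum of the exceptional divisors in the $j$th group. Put
\[
A_2=A_1-\frac1N\sum_{j=1}^nF_j,\qquad B=B_1+\frac1N\sum_{j=1}^njF_j .
\]
By \eqref{room} and Remark \ref{ample}, both $A_2$ and $\lambda A_2-B$ are ample. Moreover
\[
(tA_2-B)^n=\kappa p(t)+\gamma_0t^n .
\]
In particular $A_2^n>\gamma_0$ and $(\lambda A_2-B)^n=\gamma_0\lambda^n$.

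Finally, for $N'$ large and divisible, let $Y$ be the blow up of $\gamma_0(N')^n$ very general points of $Y_2$, with total exceptional divisor $F_0$. Then $A=A_2-F_0/N'$ is ample by Remark \ref{ample}. The divisor
\[
\lambda A-B=(\lambda A_2-B)-\frac{\lambda}{N'}F_0
\]
is nef by Theorem \ref{packing}. Its top self-intersection is zero, so it is not ample.
\end{proof}

\section{Construction of the examples}

\begin{theorem}\label{main}
The following conditions on a real number $\lambda$ are equivalent.
\begin{enumerate}
\item $\lambda=\lim\reg(\cI^m)/m$ for a nonzero proper ideal sheaf $\cI$ on some $\PP^N$.
\item $\lambda=\lim\reg(\cI_Z^m)/m$ for a nonsingular variety $Z\subsetneq\PP^N$, for some $N$.
\item Either $\lambda=1$, or $\lambda\ge2$ is algebraic and is the largest real root of its minimal polynomial.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (2) implies (1). By Theorem \ref{cel}(1) and Lemma \ref{necessary}, (1) implies (3). Assume (3). A line and a conic in $\PP^2$ give the values $1$ and $2$, so let $\lambda>2$.

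Take $Y$, $A$, $B$ as in Lemma \ref{pair}, and let $n=\dim Y$. Then $tA-B$ is nef exactly when $t\ge\lambda$. Multiply $A$ and $B$ by the same large and divisible integer. We may then assume that both are integral, and that $|A|$ embeds $Y$ in $\PP^a$ as a scheme-theoretic intersection of quadrics. Choose a multiple $R$ of $A$ such that $\cO_Y(R)$ is $0$-regular on $\PP^a$ and $R+B$ is very ample. Set
\[
\cE=\cO_Y\oplus\cO_Y(R)^{\oplus(n+1)} .
\]
Let $P=\PP(\cE)$ be the bundle of one-dimensional quotients of $\cE$, with tautological divisor $\Sigma$. Then $\Sigma$ is nef, and it is trivial on the section $Y_0\cong Y$ given by the projection $\cE\to\cO_Y$.

A $0$-regular sheaf has a linear presentation ([L], Proposition 1.8.8). Hence there is an exact sequence
\[
\cO_Y(-A)^{\oplus b}\longrightarrow\cO_Y^{\oplus(c+1)}\longrightarrow\cE\longrightarrow0 .
\]
It exhibits $P$ as the subscheme of $Y\times\PP^c$ defined by $b$ forms of bidegree $(1,1)$. Embed $P$ in $\PP^N$ through the Segre embedding of $\PP^a\times\PP^c$, so that the hyperplane class on $P$ is $H=A+\Sigma$. The Segre variety is cut out by quadrics, and $Y\times\PP^c$ is cut out in it by forms of bidegree $(2,2)$. So $\cI_P(2)$ is globally generated, and $s(\cI_P)\le2$.

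Choose $n+1$ sections of $\cO_Y(R+B)$ with no common zero. They give a nowhere vanishing section of $\cE\otimes\cO_Y(B)$. The corresponding divisor $Z\in|\Sigma+B|$ on $P$ is a $\PP^n$-bundle over $Y$, so it is nonsingular and irreducible. Numerically,
\[
tH-Z=(tA-B)+(t-1)\Sigma .
\]
This is nef for $t\ge\lambda$. For $t<\lambda$ its restriction to $Y_0$ is not nef. Thus $s_H(\cI_{Z/P})=\lambda>2\ge s(\cI_P)$, and Theorem \ref{cel} gives
\[
\lim_{m\to\infty}\frac{\reg(\cI_Z^m)}{m}=s(\cI_Z)=\lambda .\qedhere
\]
\end{proof}

\begin{theorem}\label{fields}
Let $n\ge1$, and let $K$ be a subfield of $\RR$. There is a nonzero proper ideal sheaf $\cI$ on $\PP^n$ with
\[
K=\QQ\Big(\lim_{m\to\infty}\frac{\reg(\cI^m)}{m}\Big)
\]
if and only if $[K:\QQ]\le n$.
\end{theorem}

\begin{proof}
The condition is necessary by Theorem \ref{cel}(1) and Lemma \ref{necessary}. A hyperplane gives $K=\QQ$.

Let $n=2$, and write a real quadratic field as $K=\QQ(\sqrt r)$ with an integer $r\ge9$. By Lemma \ref{thin}, $\Delta(1,1)$ is packed by $r$ copies of $\Delta(r^{-1/2},r^{-1/2})$. By Lemma \ref{nef}, $\sqrt rH-\sum E_i$ is nef on the blow up of $r$ very general points of $\PP^2$. Its square is zero, so the ideal of these points has $s=\sqrt r$. This case is the theorem of [O1].

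Let $n\ge3$. By Lemma \ref{poly}(2), $K=\QQ(\lambda)$, where $\lambda$ has an adapted polynomial $p$ of degree $n$. Apply Lemma \ref{graph} to $q=p+c$, with $c>0$ small and rational. The divisor $L=\lambda H-B$ on $X$ is ample, and $L^n=c$. Let $N$ be a large and divisible multiple of $N_0$. Choose $r=cN^n$ very general points $p_i\in\PP^n$, and put
\[
\cI=\cJ^{N/N_0}\,\mathfrak m_{p_1}\cdots\mathfrak m_{p_r}.
\]
The points lie outside the zero set of $\cJ$. So the blow up of $\cI$ is the blow up of $X$ at these points, and its exceptional divisor is $E'=(N/N_0)E+\sum E_i$. By Theorem \ref{packing},
\[
N(\lambda-\rho)H-E'=N\Big(L-\frac1N\sum_iE_i\Big)
\]
is nef. Its top self-intersection is $cN^n-r=0$, so it is not ample. Hence $s(\cI)=N(\lambda-\rho)$, and this number generates $K$.
\end{proof}

\begin{remark}
Theorem \ref{fields} becomes false if it is restricted to ideals of nonsingular varieties. For a nonsingular variety in $\PP^3$ the limit is totally real.
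\end{remark}

Indeed, it is an integer for a point or a surface. Consider a curve of degree $d$ and genus $g$ for which $s$ is cubic. Then the subvariety $V$ in the proof of Lemma \ref{necessary} is the whole blow up, so $s$ is a root of $t^3-3dt+4d+2g-2$. This polynomial has a positive constant term, hence also a negative root, and so all of its roots are real. We do not know whether the limit can be a cubic irrationality for a nonsingular curve in $\PP^3$.

\begin{thebibliography}{BHO}

\bibitem[A]{A} R. Ajit, $F$-jumping numbers can be irrational, arXiv:2605.26354.

\bibitem[B]{B} T. Bauer, A criterion for an abelian variety to be simple, arXiv:0710.3568.

\bibitem[BHO]{BHO} O. Buse, R. Hind and E. Opshtein, Packing stability for symplectic four-manifolds, Trans. Amer. Math. Soc. 368 (2016), 8209--8222.

\bibitem[CP]{CP} F. Campana and T. Peternell, Algebraicity of the ample cone of projective varieties, J. Reine Angew. Math. 407 (1990), 160--166.

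\bibitem[C]{C} S.D. Cutkosky, Irrational asymptotic behaviour of Castelnuovo--Mumford regularity, J. Reine Angew. Math. 522 (2000), 93--103.

\bibitem[CEL]{CEL} S.D. Cutkosky, L. Ein and R. Lazarsfeld, Positivity and complexity of ideal sheaves, Math. Ann. 321 (2001), 213--234.

\bibitem[CHT]{CHT} S.D. Cutkosky, J. Herzog and N.V. Trung, Asymptotic behaviour of the Castelnuovo--Mumford regularity, Compositio Math. 118 (1999), 243--261.

\bibitem[H]{H} J. Huh, Milnor numbers of projective hypersurfaces and the chromatic polynomial of graphs, J. Amer. Math. Soc. 25 (2012), 907--927.

\bibitem[I]{I} A. Ito, Nagata's conjecture and multipoint Seshadri constants via Newton--Okounkov bodies, arXiv:2612.12634.

\bibitem[K]{K} V. Kodiyalam, Asymptotic behaviour of Castelnuovo--Mumford regularity, Proc. Amer. Math. Soc. 128 (2000), 407--411.

\bibitem[LU]{LU} A. Laface and L. Ugaglia, Maximal multipoint Seshadri constants and non-polyhedral nef cones, arXiv:2612.07738.

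\bibitem[L]{L} R. Lazarsfeld, Positivity in Algebraic Geometry I, Springer, 2004.

\bibitem[N]{N} W. Niu, A vanishing theorem and asymptotic regularity of powers of ideal sheaves, arXiv:1009.0314.

\bibitem[O1]{O1} OpenAI, Nagata's conjecture for plane curves, preprint, September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, Maximal Seshadri constants on arbitrary polarized surfaces, preprint, September 2026, github.com/openai/math.

\bibitem[O3]{O3} OpenAI, Maximal multipoint Seshadri constants in higher dimensions, preprint, October 2026, github.com/openai/math.

\bibitem[Op]{Op} E. Opshtein, Singular polarizations and ellipsoid packings, Int. Math. Res. Not. 2013, 2568--2600.

\bibitem[T]{T} J. Tevelev, On OpenAI's proof of the Nagata conjecture, arXiv:2610.30050.

\end{thebibliography}

\end{document}
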